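\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Imm}{\operatorname{Im}}

\begin{document}
\title{Stable imaging beyond the ballistic depth\\ in an unknown random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study array imaging in a three-dimensional random medium whose realization is unknown, at distances where the coherent wave has disappeared. The medium consists of weak wavelength-scale inclusions on a lattice, with independent amplitudes that belong to separated phases. A two-phase composite is the basic example. Let $\ell\gg1$ be the mean free path in wavelengths. We prove that the noisy response of an array of size $\ell$ determines, with overwhelming probability, the phase of every inclusion up to a distance $\ell^{1+c}$, where $c>0$. We deduce a linear imaging functional that reconstructs arbitrary sources at that distance. Its point spread function is that of an ideal full-aperture array, and its signal-to-noise ratio tends to infinity. The optical depth is thus a power of $\ell$, whereas it is logarithmic for coherent imaging. The results hold for the acoustic wave equation with all orders of scattering.
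\end{abstract}

\section{Introduction}

A wave that crosses a finely heterogeneous medium is scattered out of its initial direction over a distance $\Sigma^{-1}$, the mean free path. Most high-resolution methods in ultrasonics, seismology and optics rely on the unscattered, or ballistic, part of the wave. Its amplitude at distance $L$ is reduced by the factor $e^{-\Sigma L/2}$. Bal, Pinaud and Ryzhik \cite{BPR} quantified the consequences for migration and for functionals of coherent interferometry type \cite{CINT}, using a single scattering model for the fluctuations. In the radiative transfer regime they found two limitations. Stability is gained only by giving up resolution. Moreover, in the presence of additive noise both signal-to-noise ratios carry the factor $e^{-\Sigma L/2}$. At larger depths one can turn to transport-based imaging \cite{BalRen}, which has a lower resolution.

Physical time reversal behaves differently. It is statistically stable, and multiple scattering improves its resolution \cite{DRF,BPZ,BR03}. The usual explanation of the difference is that time reversal propagates the data back through the true medium, which is not available in imaging. We ask whether an imaging method can perform as well, when it has access to a single unknown realization only through an array.

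We show that it can, for composites with separated phases and an array that emits as well as records. The medium is reconstructed first, one inclusion at a time, moving away from the array. The part already identified is used as a lens to focus on the next inclusion. The echo gives the amplitude of that inclusion up to a small error, and rounding then gives its phase exactly. Errors therefore do not accumulate. The main work is to prove that the lens focuses when it is many mean free paths thick and is surrounded by an unknown medium.

Several earlier works pursue the same goal. Moscoso, Novikov, Papanicolaou and Tsogka \cite{MNPT}, and then Christie et al.\ \cite{Chr}, estimate Green's functions from large data sets generated by sources in the image window, and observe super-resolution numerically. In optics, scattering layers have been inferred from the reflection matrix and compensated experimentally \cite{Kang,Najar}. On the mathematical side, the boundary control method \cite{Bel} also synthesizes waves inside an unknown medium. For piecewise constant coefficients, fixed-frequency inverse problems are Lipschitz stable, but the worst-case constants grow exponentially with a power of the number of cells \cite{Rondi,BHFS}. Rigorous kinetic limits \cite{EY,LS} describe the averaged energy density and do not recover the realization. We know of no earlier proof of stable wavelength-scale reconstruction in this regime at an optical depth that is a power of $\ell$.

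Our a priori resolvent bound, and its use together with concentration and self-consistent equations, are adapted from the work of Black, Drogin and Hern\'andez on the Anderson model \cite{BDH}. That a mismatch between two media acts as an absorption on their field correlation is known from \cite{BV,BR06}. Deciding symbols in turn and feeding the decisions back is the successive decoding of communication theory. We add two ingredients. The first is a self-averaging estimate for the whole time-reversed field in $L^4$, which we derive from the Schatten class restriction theorem of Frank and Sabin \cite{FS}. The second shows that the identified region acts as a virtual array, at a cost that is polynomial in the optical depth.

Section \ref{s:main} contains the setting and the main theorem. The functionals are defined in Section \ref{s:func}. Section \ref{s:probe} analyzes the signals from which they are built, and Section \ref{s:ana} the functionals themselves. The proofs are collected in Section \ref{s:proofs}, and Section \ref{s:conc} concludes.

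\section{Setting and main results}\label{s:main}

\subsection{Wave propagation and measurements}

The correlation length and the background speed are both set to one. The pressure solves
\begin{equation}\label{wave}
(1+\sigma V(x))\,\partial_t^2p-\Delta p=F,\quad x\in\R^3,\qquad
V=\sum_{j\in\Z^3}\omega_jv_j,\quad v_j=v(\cdot-j),
\end{equation}
with $\sigma\ll1$. Given a small $\kappa>0$, we put
\[
\ell=\sigma^{-2},\qquad \tau=\sigma^{-\kappa},\qquad L=\tau\ell,\qquad T=\tau^4\ell .
\]
The mean free path is of order $\ell$, see \eqref{Sigma}, so $\tau$ measures the optical depth. We work in a fixed frequency band $\cI=[k_-,k_+]$, with $0<k_-<k_+$. We write $\hat f(\xi)=\int e^{-i\xi\cdot x}f\,dx$, $(f,g)=\int fg$ and $\langle f,g\rangle=\int\bar fg$. Our assumptions are the following.

\begin{itemize}
\item[(A1)] The profile $v$ is real, bounded, radial and supported in $\{|x|<1/2\}$. Moreover $k_+>\sqrt3\,\pi$, and $\hat v(\xi)\ne0$ for $|\xi|\le2k_+$.
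\item[(A2)] The $\omega_j$ are independent and identically distributed, with mean zero, variance one and $|\omega_j|\le C_0$. Their law, which may depend on $\sigma$, is supported in a union of closed intervals of length at most $\tau^{-2}$, at mutual distances at least $\tau^{-3}$. The interval that contains $\omega_j$ is called the \emph{phase} of the site $j$.
\end{itemize}

For instance, (A1) holds when $v$ is the indicator function of the ball of radius $1/4$ and $k_+=2\pi$. The wavelength then equals the correlation length, which is the weak coupling regime of \cite{BPR}. Any fixed normalized law with finite support satisfies (A2) for small $\sigma$. We suppose that the lattice, $\sigma$, $v$ and the law are known. The realization $\omega$ is unknown everywhere.

As in \cite{BPR}, the array occupies a volume. We take $D=\{|x|\le\ell\}$ and denote its indicator function by $\chi$. There are two sets of data.

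\emph{Active data.} Fix a pulse $\phi\in C_c^\infty(0,1)$ such that $\tilde\phi(z)=\int e^{izt}\phi\,dt$ does not vanish at $k_+$. For $f\in L^2(D)$, let $R(t)f=\chi p(t)$, where $p$ solves \eqref{wave} with $F=\phi(t)f(x)$ and zero initial data. We observe $R+\sigma_n\mathsf n_1$, where $\mathsf n_1$ is a Gaussian white noise on $[0,T]\times D\times D$ added to the kernel of $R$.

\emph{Passive data.} Let $p$ solve \eqref{wave} with $F=0$, $p(0)=p_0$ and $\partial_tp(0)=0$. The function $p_0$ is the source to be imaged. We observe $p+\sigma_n\mathsf n_2$ on $[0,T]\times D$, where $\mathsf n_2$ is again a white noise.

The noises are independent of the medium. The ideal image in the band $\cI$ is
\[
p_0^{\cI}(x)=\frac1{(2\pi)^3}\int_{|\xi|\in\cI}e^{i\xi\cdot x}\hat p_0(\xi)\,d\xi .
\]

\subsection{Results}

In Section \ref{s:func} we define estimators $\hat\omega_j$, computed from the active data. We also define a functional $I(x)$, which is linear in the passive data and has coefficients computed from the active data. Both use auxiliary random variables, independent of the medium and of the noises.

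\begin{table}[ht]
\centering
\caption{Notation}
\begin{tabular}{c|l}
$\sigma$, $\sigma_n$ & Amplitudes of the medium fluctuations and of the noise\\
$\ell$ & Radius of the array and order of the mean free path\\
$L$, $\tau$, $T$ & Imaging distance, optical depth and recording time\\
$A$ & Set of sites whose phases have been identified\\
$G$, $G'$ & Resolvents of the true medium and of a simulated medium\\
$\Gamma$, $M$ & Mean resolvent and effective medium resolvent\\
$X$, $N$ & Time reversal operator and its mean\\
$\eps$, $\delta$ & Error sizes, $\eps=\sigma^{1/9}$ and $\delta=\sigma^{1/18}$
\end{tabular}
\end{table}

\begin{theorem}\label{thm}
Assume (A1). There is $\kappa_0>0$, depending only on $v$ and $\cI$, with the following property. Let $0<\kappa\le\kappa_0$, assume (A2), and let $\sigma_n\le\sigma^{1/6}$. Then for every $m$ and all sufficiently small $\sigma$, the following statements hold with probability at least $1-\sigma^m$.
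\begin{itemize}
\item[(i)] We have $|\hat\omega_j-\omega_j|\le\sigma^{1/20}$ for all $|j|<2L$. In particular, the phases of all these sites are recovered without error.
\item[(ii)] Simultaneously for all $p_0\in L^{4/3}(\R^3)\cap L^2(\R^3)$,
\[
\sup_{|x|\le L}\big|I(x)-p_0^{\cI}(x)\big|\le\sigma^{1/20}\big(1+\|p_0\|_{4/3}+\|p_0\|_2\big).
\]
\end{itemize}
\end{theorem}

\paragraph{Depth.} When the noise level is a power of $\sigma$, the signal-to-noise ratios computed in \cite{BPR} restrict coherent imaging to $\Sigma L=O(\log\ell)$. In Theorem \ref{thm}, $\Sigma L$ is of order $\ell^{\kappa/2}$. Propagation is then diffusive, and the ballistic factor $e^{-\Sigma L/2}$ is smaller than every power of $\sigma$.

\paragraph{Resolution and stability.} Consider a source of unit amplitude and of the size of a wavelength, with spectrum in the band. By (ii) it is reconstructed with vanishing error from one realization. The resolution is one wavelength in all directions, while the Rayleigh formula for the array $D$ gives $\tau$ wavelengths. Thus resolution is not traded for stability. Scattering is necessary for this result. Suppose that $V=0$ and that the source is centered at distance $L$, with a smooth spectrum that vanishes in a double cone around the direction of the array. By non-stationary phase its signal on $D$ is smaller than every power of $\sigma$, and is lost in a noise of size $\sigma^{1/6}$.

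\paragraph{Role of the assumptions.} We use more data than \cite{BPR}, namely the active response and long recordings. The gaps between phases are used only to round $\hat\omega_j$. The theorem does not cover a law such as the uniform distribution on an interval, for which rounding errors cannot be avoided. The exponents $\kappa_0$, $1/6$ and $1/20$ are not optimized.

\section{Imaging functionals and models}\label{s:func}

We write $Y\lesssim Z$, or $Y=\cO(Z)$, when $|Y|\le C'\tau^CZ$. The exponent $C$ depends only on $v$ and $\cI$, while $C'$ may also depend on $\kappa$, $C_0$ and $\phi$. In particular $\log(1/\sigma)\lesssim1$. The symbol $O(\cdot)$ has its ordinary meaning. For a random variable $Y$, we write $Y\prec Z$ when $(\E|Y|^n)^{1/n}\le C_n\tau^CZ$ for every $n$, with $C$ independent of $n$. Only finitely many exponents $C$ occur, and $\kappa_0$ is chosen small compared with their inverses. All estimates are uniform in $k\in\cI$.

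\subsection{Models for the measurements}

Since $T\ll\sigma^{-3}$, finite speed of propagation shows that the data do not depend on the sites $|j|>\sigma^{-3}$. We remove these sites from $V$. For $k\in\cI$, put
\[
\eta=\sigma^2\tau^{-3},\quad z=k+i\eta,\quad\lambda=\sigma z^2,\quad H=-\Delta-z^2,\quad G=G(\omega)=(H-\lambda V)^{-1}.
\]
The operator $G$ is symmetric for the bilinear form $(\cdot,\cdot)$, and $\Imm G\ge0$. Taking Laplace transforms in \eqref{wave} gives, for the active and the passive experiment,
\begin{equation}\label{laplace}
\int_0^\infty e^{izt}R(t)\,dt=\tilde\phi(z)\,\chi G\chi,\qquad
\int_0^\infty e^{izt}p(t)\,dt=-izG(1+\sigma V)p_0 .
\end{equation}
The damping $\eta$ is thus applied to the recordings, and the medium itself is lossless. We have $\|R(t)\|\le C(1+t)$, $\|p(t)\|_2\le C\|p_0\|_2$ and $\eta T=\tau$. Stopping the integrals at $T$ therefore produces \emph{negligible} errors, by which we mean errors smaller than every power of $\sigma$.

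Let $G_0$ be the operator with kernel $e^{ik|x-x'|}/(4\pi|x-x'|)$, and let $e_\xi(x)=e^{i\xi\cdot x}$. For compactly supported $b$,
\begin{equation}\label{ImG}
\langle b,\Imm G_0\,b\rangle=\frac k{16\pi^2}\int_{S^2}|\hat b(k\vartheta)|^2d\vartheta .
\end{equation}
The number $s_0=k^4\langle ve_{k\theta},G_0\,ve_{k\theta}\rangle$ does not depend on $\theta\in S^2$. Define $K$ by $K^2=z^2+\sigma^2s_0$ and $\Imm K>0$, and let $M=(-\Delta-K^2)^{-1}$. By \eqref{ImG}, $K=k+O(\sigma^2)$ and
\begin{equation}\label{Sigma}
2\Imm K=\Sigma+2\eta+O(\sigma^4),\qquad
\Sigma=\frac{\sigma^2k^4}{16\pi^2}\int_{S^2}\hat v(k\vartheta-k\theta)^2d\vartheta .
\end{equation}
This is the inverse mean free path of \cite{BPR}.

Waves are measured in norms adapted to the sphere $|\xi|=k$. Let $\Lambda$ be the Fourier multiplier with $\Lambda(\xi)^2=||\xi|^2-k^2|+\tau\sigma^2$, and let $\cH_\pm$ be the mutually dual spaces with norms $\|u\|_\pm=\|\Lambda^{\pm1}u\|_2$. Clearly
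\begin{equation}\label{L2}
\|u\|_2\le\sigma^{-1}\|u\|_+,\qquad\|f\|_-\le\sigma^{-1}\|f\|_2 .
\end{equation}
We denote the Schatten classes by $\fS^n$, the unit cube centered at $j$ by $Q_j$, and its indicator function by $1_j$.

\begin{lemma}\label{apriori}
We have $\|W\Lambda^{-1}\|_{\fS^8}^2\le C\log(1/\sigma)\|W\|_4^2$ for all $W\in L^4$. Consequently
\begin{equation}\label{L4}
\|u\|_4\lesssim\|u\|_+,\qquad\|f\|_-\lesssim\|f\|_{4/3}.
\end{equation}
Moreover $\|G\|_{-\to+}\le\sigma^{-3}$ for every realization, and $\|G\|_{-\to+}\le C\tau^4$ outside an event of negligible probability.
\end{lemma}

\subsection{Expression of the probing signals}

Let $A\subset\{|j|<2L\}$ be a deterministic set of sites. An \emph{$A$-replica} of $\omega$ is a medium $\omega'$ drawn from the law of $\omega$ conditioned on the phases in $A$, independently of $\omega$ given these phases. Anyone who knows the phases in $A$ can simulate it. The media $\omega$ and $\omega'$ have the same law, and the pairs $(\omega_j,\omega_j')$ are independent. By (A2),
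\[
\E\,\omega_j\omega_j'=\rho\,1_A(j),\qquad1-\tau^{-4}\le\rho\le1 .
\]
Put $G'=G(\omega')$ and
\[
X=\sigma^2G\chi G'^*,\qquad N=\E X,\qquad\Gamma=\E G .
\]
The operator $X$ describes a time reversal experiment whose first step is simulated in $\omega'$ and whose second step takes place in $\omega$. By conditional independence,
\[
\langle a,Na\rangle=\sigma^2\,\E\big\|\chi\,\E[G^*a\mid\text{phases in }A]\big\|_2^2\ge0 .
\]

Given a site $y$ with $|y|<2L$ and $\beta\in C^\infty(S^2)$, we wish to produce the focusing wave
\[
w_{y,\beta}(x)=\int_{S^2}\beta(\theta)e^{ik\theta\cdot(x-y)}d\theta .
\]
Let $c_0$ be the constant of Lemma \ref{deconv} below, and fix $h\in C_c^\infty(c_0/4,c_0/2)$ with $\int h=4\pi$. We introduce the \emph{virtual source}
\[
u_{y,\beta}(y-s\theta)=h(s/\ell)\,\beta(\theta)\,\frac{e^{-iKs}}s,\qquad s>0,\ \theta\in S^2,
\]
and define the \emph{probing signal} $f[A,y,\beta]\in L^2(D)$ by
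\begin{equation}\label{probe}
a=(N+\eps\Lambda^{-2})^{-1}\sigma^2Mu_{y,\beta},\qquad f[A,y,\beta]=\sigma^2\chi G'^*a .
\end{equation}
The inverse exists as a map $\cH_+\to\cH_-$ because $N\ge0$. The vector $a$ is deterministic, and the signal is linear in $\beta$. The field it generates in the true medium is $Gf=Xa$.

Put $c_1=c_0^2/16$. We call $(A,y,\beta)$ \emph{admissible} in either of two cases:
\begin{itemize}
\item[(a)] $u_{y,\beta}$ is supported in $D$;
\item[(b)] for some $r\le2L$, $A\supset\{|j|<r\}$ and $u_{y,\beta}$ is supported in $\{|x|\le r-2c_1\ell\}$.
\end{itemize}
Finally we write $\beta^x(\theta)=e^{-ik\theta\cdot x}\beta(\theta)$. Replacing $\beta$ by $\beta^x$ translates $w_{y,\beta}$ by $x$ and preserves admissibility.

\subsection{Expression of the medium functional}\label{s:med}

Here $k=k_+$. A site on the edge of the identified region can be illuminated from one side only. The next lemma shows that this is enough to isolate it.

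\begin{lemma}\label{deconv}
There is $c_0\in(0,1)$ with the following property. For each $\nu\in S^2$ there are $\beta_\nu\in C^\infty(S^2)$, supported in $\{\theta\cdot\nu\ge c_0\}$, and a Schwartz function $m_\nu$, with seminorms bounded uniformly in $\nu$, such that
\[
\int_{\R^3}m_\nu(x)\,\big(v_j,w_{y,\beta_\nu^x}^2\big)\,dx=1_{\{j=y\}},\qquad j,y\in\Z^3 .
\]
\end{lemma}

Order the sites $|y|<2L$ by increasing modulus, breaking ties arbitrarily. Let $A_y$ be the set of sites that precede $y$, and suppose that their phases are known. Draw two conditionally independent $A_y$-replicas $\omega'$ and $\omega''$. Let $\nu=y/|y|$, with any $\nu$ if $y=0$. Form $f_x=f[A_y,y,\beta_\nu^x]$ from $\omega'$, and for any medium $\tilde\omega$ put
\[
\Phi(\tilde\omega)=\frac1\lambda\int_{\R^3}m_\nu(x)\,\big(f_x,G(\tilde\omega)f_x\big)\,dx .
\]
The number $\Phi(\omega)$ involves only $\chi G\chi$. Let $\Phi^{\rm obs}$ be the value obtained for it from the first identity in \eqref{laplace}, using the noisy data on $[0,T]$. We set
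\begin{equation}\label{estimator}
\hat\omega_y=\omega_y''+\operatorname{Re}\big(\Phi^{\rm obs}-\Phi(\omega'')\big).
\end{equation}
We assign to $y$ the phase nearest to $\hat\omega_y$ and pass to the next site. The data are recorded only once, since the responses to the $f_x$ follow by linearity. No search over candidate media is involved.

The triples used here are admissible. If $|y|\le\ell/2$, then (a) holds. Otherwise, on the support of the virtual source we have $s\le c_0|y|$, so $|y-s\theta|^2\le|y|^2-c_0s|y|$. Hence $|y-s\theta|\le|y|-c_0^2\ell/8$, and (b) holds with $r=|y|$.

\subsection{Expression of the source functional}\label{s:src}

Now take $A=\{|j|<2L\}$ and one $A$-replica. For $|x|\le L$, let $y$ be the site with $x\in Q_y$. Let $f_{x,k}=f[A,y,\beta]$ at frequency $k$, with $\beta(\theta)=e^{-ik\theta\cdot(x-y)}$. This triple satisfies (b) with $r=2L$. We define
\begin{equation}\label{I}
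I(x)=\frac i{(2\pi)^3}\int_{\cI}k\int_0^Te^{izt}\big(f_{x,k},\,p(t)+\sigma_n\mathsf n_2(t)\big)\,dt\,dk .
\end{equation}

\section{Analysis of the probing signals}\label{s:probe}

\subsection{Average of the field}

The mean resolvent need not be close to $M$ in operator norm, because the lattice causes Bragg reflection in exceptional directions. The two are close on waves that are spread in angle. We express this with the norm
\[
\|u\|_\star=\|u\|_++\sup_{k/2\le|\xi|\le2k}\Lambda(\xi)^2|\hat u(\xi)|+\sigma^3\big\||x|u\big\|_2 .
\]

\begin{proposition}\label{mean}
Let $B=\chi+\rho k^4\sum_{j\in A}v_jNv_j$. Then
\begin{align}
\|N-\sigma^2\Gamma B\Gamma^*\|_{-\to+}&\lesssim\eps,\label{BS}\\
\|\Gamma(-\Delta-K^2)u-u\|_+&\lesssim\eps\|u\|_\star .\label{Dyson}
\end{align}
Moreover $\|(\Gamma-M)b\|_+\lesssim\eps\|b\|_2$ if $b\in L^2(Q_y)$ and $|y|\le2L$.
\end{proposition}

In \eqref{BS}, only the identified sites reradiate, and the others absorb. The resulting transport problem is almost conservative inside $A$. Its solution therefore decays polynomially with the depth.

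\begin{proposition}\label{illum}
Let $A\supset\{|j|<r\}$ with $r\le2L$, and let $|y|\le r-c_1\ell$. Then, for $b\in L^2(Q_y)$,
\[
\langle b,\Imm G_0\,b\rangle\lesssim\langle b,Nb\rangle+\eps\|b\|_2^2 .
\]
\end{proposition}

The identified region is thus lit from all directions, and it can be used as an array.

\begin{proposition}\label{synth}
Let $(A,y,\beta)$ be admissible with $\|\beta\|_{C^3}\le1$. The vector $a$ in \eqref{probe} satisfies $\|a\|_-\lesssim\delta^{-1}$ and $\|Na-w_{y,\beta}\|_4\lesssim\delta$. Also $\|w_{y,\beta}\|_4\le C$.
\end{proposition}

\subsection{Fluctuations of the field}

\begin{proposition}\label{fluct}
For deterministic $a,b$ with $\|a\|_-,\|b\|_-\le1$, and for every site $j$,
\[
|\langle b,(X-N)a\rangle|\prec\sigma,\qquad\|(X-N)a\|_4\prec\sigma^{1/4},\qquad\|1_j(X-N)1_j\|_{2\to2}\prec\eps .
\]
The same bounds hold for $G-\Gamma$.
\end{proposition}

The $L^4$ norm is the relevant one because the echo of an inclusion is quadratic in the field, and the echoes of independent inclusions add in mean square. Since $\sigma^{1/4}\delta^{-1}\le\delta$, Propositions \ref{synth} and \ref{fluct}, Lemma \ref{apriori} and \eqref{L2} give, for every admissible triple,
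\begin{equation}\label{focus}
\|Gf[A,y,\beta]-w_{y,\beta}\|_4\prec\delta\|\beta\|_{C^3},\qquad
\|f[A,y,\beta]\|_2\prec\sigma\delta^{-1}\|\beta\|_{C^3}.
\end{equation}

\section{Analysis of the functionals}\label{s:ana}

We call the procedure of Sections \ref{s:med} and \ref{s:src} \emph{ideal} when every replica is drawn from the true phases instead of the assigned ones.

\begin{proposition}\label{pmed}
For the ideal procedure, $|\hat\omega_y-\omega_y|\prec\delta$ uniformly in $|y|<2L$.
\end{proposition}

\begin{proposition}\label{psrc}
For the ideal procedure, uniformly in $y$,
\[
\sup_{x\in Q_y,\,|x|\le L}\ \sup_{p_0}\ \frac{|I(x)-p_0^{\cI}(x)|}{1+\|p_0\|_{4/3}+\|p_0\|_2}\prec\delta .
\]
\end{proposition}

These two propositions imply Theorem \ref{thm}. Choose $\kappa_0$ so that $\tau^C\delta\le\sigma^{1/19}$, and $\sigma^{1/20}<\tau^{-3}/2$ for small $\sigma$. There are at most $\sigma^{-9}$ sites to consider. Markov's inequality with a high moment and a union bound show that the ideal procedure satisfies (i) and (ii) with probability at least $1-\sigma^m$. Run the actual procedure with the same auxiliary random variables. On this event, if the phases assigned in $A_y$ are correct, then the two procedures compute the same $\hat\omega_y$, and the phase assigned to $y$ is also correct. The first set $A_y$ is empty. By induction the two procedures coincide, which proves the theorem.

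\section{Proofs}\label{s:proofs}

\subsection{Proof of Lemma \ref{apriori}}

Let $T_r$ be the Fourier multiplier given by surface measure on $\{|\xi|=r\}\subset\R^3$. By \cite[Theorem 2]{FS}, $\|WT_1\overline W\|_{\fS^4}\le C\|W\|_4^2$. Scaling gives the same bound for $T_r$ with an extra factor $r^{1/2}$. Therefore
\[
\|W\Lambda^{-2}\overline W\|_{\fS^4}\le C\|W\|_4^2\int_0^\infty\frac{r^{1/2}\,dr}{|r^2-k^2|+\tau\sigma^2}\le C\log(1/\sigma)\|W\|_4^2 .
\]
This is the first claim. It implies $\|Wu\|_2\lesssim\|W\|_4\|u\|_+$, and \eqref{L4} follows by duality.

Let $u=Gf$. The imaginary part of $\langle u,f\rangle=\|\nabla u\|_2^2-z^2\int(1+\sigma V)|u|^2$ gives
\begin{equation}\label{energy}
k\eta\|u\|_2^2\le\|u\|_+\|f\|_- .
\end{equation}
The real part then gives $\|u\|_+^2\le C\|u\|_{H^1}^2\le C\eta^{-1}\|u\|_+\|f\|_-$. This proves the deterministic bound.

The noncommutative Khintchine inequality \cite{Buch}, with symmetrization, states that for self-adjoint operators $A_j$ and even $n$,
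\[
\Big(\E\big\|\textstyle\sum\omega_jA_j\big\|_{\fS^n}^n\Big)^{1/n}\le CC_0\sqrt n\,\big\|\big(\sum A_j^2\big)^{1/2}\big\|_{\fS^n}.
\]
Take $A_j=\sigma\Lambda^{-1}v_j\Lambda^{-1}$. Since $v_j\Lambda^{-2}v_j\le C\log(1/\sigma)1_j$,
\[
\textstyle\sum A_j^2\le C\sigma^2\log(1/\sigma)\,\Lambda^{-1}1_{\{|x|\le2\sigma^{-3}\}}\Lambda^{-1}.
\]
This operator has norm at most $C\tau^{-1}\log(1/\sigma)$ and $\fS^4$ norm at most $\sigma^{-C}$. Choosing $n$ close to $\tau^{1/4}$ and using Markov's inequality, we find $\|\sigma V\|_{+\to-}\le\tau^{-1/4}$ outside an event of negligible probability. When this bound holds, the equation
\[
(-\Delta-k^2-i\tau\sigma^2)u=f+\lambda Vu+(z^2-k^2-i\tau\sigma^2)u
\]
yields $\|u\|_+\le C\|f\|_-+C\tau^{1/2}\sigma\|u\|_2$. By \eqref{energy}, the last term is at most $C\tau^2(\|u\|_+\|f\|_-)^{1/2}$. Hence $\|u\|_+\le C\tau^4\|f\|_-$.

\subsection{Proof of Proposition \ref{fluct}}\label{s:pfl}

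We first record three facts that are also used later.

Let $\cG$ be the event on which $G$ and $G'$ satisfy the last bound of Lemma \ref{apriori}. On $\cG$, \eqref{L2} gives $\|X\|_{-\to+}\lesssim1$. All our operators are always bounded by powers of $1/\sigma$, and there are polynomially many sites. The complement of $\cG$ thus contributes a negligible amount to every moment, and we omit it.

Next, change $\omega_j$ by an amount $d$ with $|d|\le2C_0$. By \eqref{L4}, the restriction $\cH_+\to L^2(Q_j)$ and its adjoint have norm $\cO(1)$. On $\cG$ we may therefore sum the Neumann series, and the new resolvent is
\begin{equation}\label{tmat}
G+Gt_jG,\qquad t_j=\lambda d\,v_j(1-\lambda d\,1_jGv_j)^{-1}=\lambda d\,v_j+\cO(\sigma^2),
\end{equation}
where $t_j$ acts on $L^2(Q_j)$.

Finally, let $Y$ be a function of finitely many independent variables, with values in $\mathcal E=\mathbb C$ or $\mathcal E=L^4(\R^3)$. Let $Y^j$ be its value when the $j$-th variable is resampled. For $n\ge2$,
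\begin{equation}\label{ES}
\E\|Y-\E Y\|_{\mathcal E}^n\le C_n\,\E\Big\|\Big(\sum_j|Y^j-Y|^2\Big)^{1/2}\Big\|_{\mathcal E}^n .
\end{equation}
Indeed, $Y-\E Y$ is the sum of the martingale differences $\E[Y-Y^j\mid\mathcal F_j]$, where $\mathcal F_j$ is generated by the first $j$ variables. Since $\mathcal E$ is a UMD space, we may insert independent random signs in this sum. Stein's inequality then removes the conditional expectations. The Khintchine--Kahane inequalities turn the random sum into the square function. These three standard results are in \cite[Chapters 3 and 4]{HNVW}.

We apply \eqref{ES} to $\psi=Xa$, with the pairs $(\omega_j,\omega_j')$ as variables. Put $u=G'^*a$ and $\mu_j=\|1_j\psi\|_2+\|1_ju\|_2$. On $\cG$, \eqref{L2} and \eqref{L4} give
\begin{equation}\label{mu}
\|\mu\|_{\ell^4}\lesssim1,\qquad\|\mu\|_{\ell^2}\lesssim\sigma^{-1}.
\end{equation}
Using \eqref{tmat} for both media, we obtain
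\begin{equation}\label{diff}
\psi^j-\psi=Gb_j+Xb_j',\qquad b_j'=t_j'^*u,\qquad b_j=t_j(\psi+Xb_j').
\end{equation}
The functions $b_j$ and $b_j'$ are supported in $Q_j$ and have $L^2$ norm $\cO(\sigma\mu_j)$. Define $\cD:\ell^2\to L^2$ by $\cD g=\Lambda\sum g_j(\psi^j-\psi)$. The supports are disjoint, so H\"older's inequality gives
\[
\big\|\textstyle\sum g_jb_j\big\|_{4/3}+\big\|\sum g_jb_j'\big\|_{4/3}\lesssim\sigma\|g\|_{\ell^2}\|\mu\|_{\ell^4}.
\]
Together with \eqref{L4} and \eqref{mu}, this shows that
\[
\|\cD\|\lesssim\sigma,\qquad\|\cD\|_{\fS^2}^2\lesssim\sigma^2\textstyle\sum\mu_j^2\lesssim1 .
\]
The first estimate of the proposition follows from \eqref{ES} and $\sum|\langle b,\psi^j-\psi\rangle|^2\le\|\cD\|^2$.

For the second, let $\|W\|_4=1$. By H\"older's inequality in Schatten classes and Lemma \ref{apriori},
\[
\Big(\int|W|^2\sum_j|\psi^j-\psi|^2\Big)^{1/2}=\|W\Lambda^{-1}\cD\|_{\fS^2}\lesssim\|\cD\|_{\fS^{8/3}}\le\|\cD\|^{1/4}\|\cD\|_{\fS^2}^{3/4}\lesssim\sigma^{1/4}.
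\]
The supremum of the left side over $W$ is the $L^4$ norm of the square function, and \eqref{ES} applies.

For the third, write $1_j(X-N)1_j=JYJ^*$ with $J=1_j\Lambda^{-1}$ and $Y=\Lambda(X-N)\Lambda$. We have $\|Y\|\prec1$, and the $n$-th singular value of $J$ is $\cO(n^{-1/8})$. Truncating $J$ at rank $n$ thus produces an error $\prec n^{-1/8}$. What remains is an $n\times n$ matrix with entries $\prec\sigma$, so its norm is $\prec n\sigma$. We take $n=\lceil\sigma^{-8/9}\rceil$.

The proof for $G$ is the same, with $\psi=Ga$ and $b_j'=0$.

\subsection{Proof of Proposition \ref{mean}}

\paragraph{Step 1: closed equations.} We keep the notation of Section \ref{s:pfl}. Fix $j$, and mark with $\circ$ the quantities computed with $\omega_j=\omega_j'=0$. They are independent of $(\omega_j,\omega_j')$. On $\cG$, \eqref{tmat} and \eqref{diff} show that $G^\circ-G$ and $X^\circ-X$ are $\cO(\sigma)$, and that $\psi^\circ-\psi$ and $u^\circ-u$ are $\cO(\sigma\mu_j)$ in $L^2(Q_j)$. Applying the same formulas in the opposite direction gives, in $L^2(Q_j)$,
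\[
\psi=\psi^\circ+\lambda\omega_jG^\circ v_j\psi^\circ+\bar\lambda\omega_j'X^\circ v_ju^\circ+\cO(\sigma^2\mu_j).
\]
Multiply by $\lambda\omega_jv_j$ and take the expectation, using independence. Then remove the marks $\circ$. Finally replace $v_jGv_j$ and $v_jXv_j$ by their means, using Proposition \ref{fluct} and the Cauchy--Schwarz inequality. Since $\lambda=\sigma k^2+O(\sigma^3)$, we obtain
\[
\E[\lambda\omega_jv_j\psi]=\sigma^2k^4\big(v_j\Gamma v_jNa+\rho1_A(j)\,v_jNv_j\Gamma^*a\big)+r_j,
\qquad\|r_j\|_2^2\lesssim\sigma^4\eps^2\,\E\mu_j^2,
\]
with $r_j$ supported in $Q_j$. By \eqref{mu} and \eqref{L2}, $\|\sum r_j\|_-\lesssim\eps$.

Let $\Pi=\sigma^2k^4\sum_{|j|\le\sigma^{-3}}v_j\Gamma v_j$. We average the equation $H\psi=\sigma^2\chi u+\lambda V\psi$, and repeat the argument with $Ga$ in place of $\psi$. As operators on $\cH_-$,
\[
(H-\Pi)N=\sigma^2B\Gamma^*+\cO(\eps),\qquad(H-\Pi)\Gamma=1+\cO(\eps).
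\]
The operators $H$, $\Pi$ and $\Gamma$ are symmetric for $(\cdot,\cdot)$. Transposing the second identity gives
\begin{equation}\label{left}
\Gamma(H-\Pi)=1+\cO(\eps)\quad\text{on }\cH_+ .
\end{equation}
Applying $\Gamma$ to the first identity now proves \eqref{BS}.

\paragraph{Step 2: Bragg terms.} Let $P_0$ be an operator on $L^2(Q_0)$ of norm $\cO(1)$, and let $P$ be the sum of its translates over $\Z^3$. The symbol $s_P(\xi)=\langle e_\xi,P_0e_\xi\rangle$ satisfies $|s_P|+|\nabla s_P|\lesssim1$. We claim that
\begin{equation}\label{bragg}
\sigma^2\|Pu-s_P(-i\nabla)u\|_-\lesssim\sigma\|u\|_\star .
\end{equation}
Outside the annulus $k/2\le|\xi|\le2k$ we have $\Lambda\ge c$. By \eqref{L2}, the input and output frequencies outside the annulus therefore contribute $\cO(\sigma\|u\|_+)$. For the others we use the Poisson formula
\[
\widehat{Pu}(\xi)=\sum_{\zeta\in2\pi\Z^3}\langle e_\xi,P_0e_{\zeta+\xi}\rangle\,\hat u(\zeta+\xi).
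\]
The term $\zeta=0$ is $s_P\hat u$, and a bounded number of terms $\zeta\ne0$ remain. In the coordinates $r=|\xi|$ and $r'=|\zeta+\xi|$, the volume element is $2\pi rr'|\zeta|^{-1}dr\,dr'$. Hence
\[
\int_{r,r'\le2k}\Lambda(\xi)^{-2}\Lambda(\zeta+\xi)^{-4}d\xi\le C\sigma^{-2}\log(1/\sigma),
\]
which proves \eqref{bragg}.

Suppose in addition that $s_P=s_*+\cO(\eps)$ on the sphere $|\xi|=k$, for some constant $s_*$. Then $|s_P-s_*|\lesssim\eps+\Lambda^2$ everywhere, so \eqref{bragg} gives
\begin{equation}\label{bragg2}
\sigma^2\|Pu-s_*u\|_-\lesssim\eps\|u\|_\star .
\end{equation}

\paragraph{Step 3: the effective wavenumber.} Take $P_0=k^4v\Gamma v$, so that $\Imm s_P\ge0$. The resolvent is a Laplace transform of the wave group. By finite speed of propagation, for $|j|\le\sigma^{-3}/2$ the block $1_jG1_j$ differs negligibly from that of the untruncated medium, which is stationary under lattice shifts. Thus $\Pi$ and $\sigma^2P$ agree on these cells up to a negligible error. The $L^2$ norm of $u$ on the other cells is at most $C\|u\|_\star$. It follows that $\|(\Pi-\sigma^2P)u\|_-\lesssim\sigma\|u\|_\star$, and by \eqref{left},
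\begin{equation}\label{left2}
\|\Gamma(H-\sigma^2P)u-u\|_+\lesssim\eps\|u\|_\star .
\end{equation}

Let $M_1$ be the multiplier $(|\xi|^2-z^2-\sigma^2s_P(\xi))^{-1}$. The imaginary part of the denominator is at most $-2k\eta$. Hence $|M_1(\xi)|\lesssim\Lambda^{-2}$ and $|\nabla M_1(\xi)|\lesssim\sigma^{-2}\Lambda^{-2}$. The same bounds hold for $M$. With \eqref{L2} and \eqref{L4}, they give
\begin{equation}\label{nice}
\|M_1b\|_\star+\|Mb\|_\star\lesssim\|b\|_2,\qquad b\in L^2(Q_y),\ |y|\le2L .
\end{equation}
Take $b=ve_{k\theta}$ and $u=M_1b$ in \eqref{bragg} and \eqref{left2}. We obtain
\[
s_P(k\theta)=k^4\langle b,\Gamma b\rangle=\frac{k^4}{(2\pi)^3}\int\frac{|\hat b(\xi)|^2\,d\xi}{|\xi|^2-z^2-\sigma^2s_P(\xi)}+\cO(\eps).
\]
Replacing $s_P(\xi)$ by $s_P(k\xi/|\xi|)$ changes the multiplier by $\cO(\sigma^2\Lambda^{-2})$, and the integral by $\cO(\sigma^2)$. On each ray we are left with a Cauchy integral in the variable $|\xi|^2$, whose density is smooth near $k^2$. It is evaluated at a point of the upper half-plane within $\cO(\sigma^2)$ of $k^2$. Such an integral is H\"older continuous of order $1/2$ up to the real axis. We may therefore move the point to $k^2+i0$, at a total cost $\cO(\sigma)$. This gives $s_P(k\theta)=s_0+\cO(\eps)$.

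Now \eqref{Dyson} follows from \eqref{bragg2} and \eqref{left2}. The last statement of the proposition follows from \eqref{nice}.

\subsection{Proof of Proposition \ref{illum}}

\paragraph{Step 1: a transport equation.} Let $b\in L^2(Q_y)$, with $\|b\|_2\le C$ and $|y|\le2L$. For $j\ne y$, write $d=|y-j|$ and $\vartheta=(y-j)/d$. Proposition \ref{mean} and complex conjugation give
\[
\langle b,Nb\rangle=\sigma^2\langle M^*b,BM^*b\rangle+\cO(\eps).
\]
The function $M^*b$ is bounded. Expanding its kernel, we find for $x\in Q_j$
\[
M^*b(x)=\frac{e^{-i\bar Kd}}{4\pi d}\Big(e^{ikd}\,\hat b(k\vartheta)\,e^{ik\vartheta\cdot x}+O(d^{-1}+\sigma^2)\Big).
\]
Define $q(j,\theta)=\langle v_je_{k\theta},Nv_je_{k\theta}\rangle\ge0$. Summing over the cells gives
\begin{equation}\label{RTE}
\langle b,Nb\rangle=\sum_{j\ne y}\frac{\sigma^2e^{-2d\Imm K}}{16\pi^2d^2}|\hat b(k\vartheta)|^2\Big(|Q_j\cap D|+\rho k^41_A(j)\,q(j,\vartheta)\Big)+\cO(\eps).
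\end{equation}

Let $\Theta(\theta,\vartheta)$ be the probability density in $\vartheta$ proportional to $\hat v(k\vartheta-k\theta)^2$. It is smooth, depends only on $\theta\cdot\vartheta$, and is bounded below by (A1). Define the positive operator
\[
\cK f(y,\theta)=\rho\sum_{j\ne y}\frac{\Sigma\,e^{-2d\Imm K}}{d^2}\,\Theta(\theta,\vartheta)f(j,\vartheta).
\]
Let $q_r=q\,1_{\{|j|<r\}}$. With $b=v_ye_{k\theta}$, \eqref{RTE} implies
\begin{equation}\label{super}
q\ge\cK q_r+S-\eps'\quad\text{for }|y|<r,\qquad\eps'=\cO(\eps).
\end{equation}
Here $S\ge0$ is the contribution of $D$. For each fixed $R$, we have $S\ge c(R)>0$ when $\Sigma|y|\le R$.

Let $s$ be a standard exponential variable, and let $\vartheta$ be independent of $s$ with density $\Theta(\theta,\cdot)$. Denote their expectation by $\mathbf E$. If $f(j,\vartheta)=\tilde f(\Sigma j,\vartheta)$ with $\tilde f$ bounded and Lipschitz, comparison of the sum with an integral gives
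\begin{equation}\label{riemann}
\cK f(y,\theta)=\rho\,\mathbf E\big[e^{-\eta's}\tilde f(\Sigma y-s\vartheta,\vartheta)\big]+O(\sigma),\qquad\eta'=\frac{2\Imm K}\Sigma-1 .
\end{equation}
By \eqref{Sigma}, $\eta'$ is positive and of order $\tau^{-3}$. In particular $\cK1\le1$.

\paragraph{Step 2: a barrier.} We have $\mathbf E\vartheta=g\theta$ with $|g|\le1-c$. Put $\gamma=g/(1-g)$ and $Y=\gamma\theta-(s+\gamma)\vartheta$. Then $\mathbf EY=0$, and $Y$ has bounded moments of all orders. For unit vectors $e$, conditioning on $\vartheta$ gives $\mathbf E(Y\cdot e)^2\ge\mathbf E(\vartheta\cdot e)^2\ge c$.

Let $F(Z)=\langle Z\rangle^{-\alpha}$, where $\langle Z\rangle^2=1+|Z|^2$. By Taylor's formula,
\[
\mathbf EF(Z+Y)-F(Z)=\frac\alpha2\langle Z\rangle^{-\alpha-2}\Big((\alpha+2)\frac{\mathbf E(Y\cdot Z)^2}{\langle Z\rangle^2}-\mathbf E|Y|^2\Big)+O_\alpha\big(\langle Z\rangle^{-\alpha-3}\big).
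\]
We fix $\alpha$ and then $R_0$, depending only on $v$ and $\cI$, so that the right side is at least $\langle Z\rangle^{-\alpha-2}$ for $|Z|\ge R_0$.

Put $f(y,\theta)=F(Z)$ with $Z=\Sigma y-\gamma\theta$. By \eqref{riemann},
\[
\cK f\ge\mathbf EF(Z+Y)-C\tau^{-3}F(Z)-C\sigma .
\]
For $|y|<r$ we have $|Z|\le C\tau$, so the last two terms are much smaller than $\langle Z\rangle^{-\alpha-2}$. Where $|Z|\le R_0$, the source $S$ is bounded below. Hence there is a constant $C_1$ such that
\begin{equation}\label{sub}
\cK f+C_1S\ge f+c\tau^{-\alpha-2}\quad\text{for }|y|<r .
\end{equation}

\paragraph{Step 3: comparison.} Let $f_0$ be the supremum of $f$ over $|y|\ge r$. Let $m$ be the maximum of $f-f_0-C_1q$ over $|y|<r$ and $\theta\in S^2$. Suppose that $m>0$. Then $f-f_0-C_1q_r\le m$ on all of $\Z^3\times S^2$. Apply $\cK$ at a point where the maximum is attained, and use $\cK1\le1$, \eqref{super} and \eqref{sub}:
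\[
m\ge\cK f-f_0-C_1\cK q_r\ge m+c\tau^{-\alpha-2}-C_1\eps' .
\]
This is impossible when $\kappa$ and $\sigma$ are small. So $m\le0$, and
\[
C_1q\ge f-f_0\ge c\tau^{-\alpha-1}\quad\text{on the ball }\Sigma|y|\le\Sigma r-2|\gamma|-1 .
\]

If $\Sigma r\ge2|\gamma|+3$, every site $|y|<r$ is within distance $C\ell$ of at least $c\ell^3$ sites of this ball. Then \eqref{super} gives $q\ge c\tau^{-\alpha-1}$ for all $|y|<r$. If $\Sigma r<2|\gamma|+3$, the same bound follows from $q\ge S-\eps'$.

Finally let $|y|\le r-c_1\ell$ and $\|b\|_2=1$. Keep in \eqref{RTE} only the sites with $d<c_1\ell$, and insert the lower bound for $q$. The function $|\hat b(k\vartheta)|^2$ is uniformly Lipschitz in $\vartheta$. Comparison with an integral therefore gives
\[
\langle b,Nb\rangle\ge c\tau^{-\alpha-1}\int_{S^2}|\hat b(k\vartheta)|^2d\vartheta-\cO(\eps).
\]
We conclude with \eqref{ImG}.

\subsection{Proof of Proposition \ref{synth}}

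Write $u=u_{y,\beta}$, $w=w_{y,\beta}$ and $\psi_*=\sigma^2Mu$. One integration by parts in the cosine of the polar angle gives
\begin{equation}\label{osc}
\Big|\int_{S^2}e^{i\theta\cdot x}b(\theta)\,d\theta\Big|\le\frac{C\|b\|_{C^1}}{1+|x|}.
\end{equation}
In particular $|w(y+x)|\le C/(1+|x|)$, and $\|w\|_4\le C$.

\paragraph{Step 1: the virtual source focuses.} We have
\[
\psi_*(y+x)=\frac{\sigma^2}{4\pi}\int_0^\infty\!\!\int_{S^2}\frac{s\,e^{iK(|x+s\theta|-s)}}{|x+s\theta|}\,h(s/\ell)\beta(\theta)\,d\theta\,ds .
\]
For $|x|\le\sigma^{-1/2}$ we have $|x+s\theta|-s=\theta\cdot x+O(\sigma)$, so $\psi_*=w+O(\sigma)$ there.

For larger $x$, let $u_0=u(y+\cdot)$. This function and its angular derivatives of order at most three have $L^2$ norm $O(\sigma^{-1})$. Angular derivatives commute with the Fourier transform, and $H^3(S^2)\subset C^1(S^2)$. Fourier inversion, \eqref{osc} and the Cauchy--Schwarz inequality give
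\[
|\psi_*(y+x)|\le\frac{C\sigma^2}{|x|}\int_0^\infty\frac{r\|\hat u_0(r\,\cdot)\|_{H^3(S^2)}}{|r^2-K^2|}\,dr
\le\frac{C\sigma}{|x|}\Big(\int_0^\infty\frac{dr}{|r^2-K^2|^2}\Big)^{1/2}\le\frac C{|x|}.
\]
Combining the two regions, we obtain
\begin{equation}\label{debye}
\|\psi_*-w\|_4\le C\sigma^{1/8}.
\end{equation}

Next, a direct computation gives
\[
(\Delta+K^2)u=\frac{e^{-iKs}}s\Big((\sigma^4h''-2iK\sigma^2h')\beta+s^{-2}h\,\Delta_{S^2}\beta\Big).
\]
The right side has $L^2$ norm $O(\sigma)$. By \eqref{osc}, its Fourier transform is bounded for $|\xi|\ge k/2$. Since $u$ is supported in $\{|x|\le3L\}$, it follows that $\|u\|_\star\lesssim1$. The symbol of $\sigma^2M$ is bounded and has gradient $O(\sigma^{-2})$, so also $\|\psi_*\|_\star\lesssim1$. By \eqref{Dyson},
\begin{equation}\label{GammaU}
\|\psi_*-\sigma^2\Gamma u\|_+\lesssim\eps .
\end{equation}

\paragraph{Step 2: the virtual source can be synthesized.} We claim that, for all $a'\in\cH_-$,
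\begin{equation}\label{obs}
|\langle a',\psi_*\rangle|^2\lesssim\langle a',Na'\rangle+\eps\|a'\|_-^2 .
\end{equation}
Put $U=\Gamma^*a'$. Then $\sigma\|U\|_2\lesssim\|a'\|_-$, and by \eqref{BS},
\[
\sigma^2\langle U,BU\rangle=\langle a',Na'\rangle+\cO(\eps\|a'\|_-^2).
\]
In view of \eqref{GammaU}, it suffices to bound $\sigma^4|\langle U,u\rangle|^2$.

In case (a), $u=\chi u$. Since $\sigma\|u\|_2\le C$ and $\chi\le B$, the Cauchy--Schwarz inequality gives $\sigma^4|\langle U,u\rangle|^2\le C\sigma^2\langle U,BU\rangle$.

In case (b), let $P=\sum_{j\in\Z^3}v_j(\Imm G_0)v_j$, and let $P'$ be the same sum restricted to $|j|\le r-c_1\ell$. Then $Pu=P'u$. On the sphere $|\xi|=k$, the symbol $s_P$ equals the constant $s_*=k^{-4}\Imm s_0\ge c$. By \eqref{bragg2},
\[
\sigma^2s_*\langle U,u\rangle=\sigma^2\langle U,P'u\rangle+\cO(\eps\|a'\|_-).
\]
The operator $P'$ is bounded and nonnegative. We use the Cauchy--Schwarz inequality for $P'$, and then Proposition \ref{illum} with $b=v_jU$:
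\[
\sigma^4|\langle U,P'u\rangle|^2\le C\sigma^2\langle U,P'U\rangle\lesssim\sigma^2\langle U,BU\rangle+\eps\sigma^2\|U\|_2^2 .
\]
This proves \eqref{obs} in both cases.

Now take $a'=a$. By \eqref{probe}, $\langle a,\psi_*\rangle=\langle a,Na\rangle+\eps\|a\|_-^2$, and \eqref{obs} shows that this number is $\cO(1)$. Hence
\[
\|a\|_-\lesssim\eps^{-1/2}=\delta^{-1},\qquad\|Na-\psi_*\|_+=\eps\|a\|_-\lesssim\delta .
\]
The proposition follows from \eqref{L4} and \eqref{debye}.

\subsection{Proof of Lemma \ref{deconv}}

Fix $r_0\in(\sqrt3\pi,k)$ and put $c_0=(k-r_0)/(4k)$. The open ball of radius $r_0$ contains $[-\pi,\pi]^3$. We may thus choose $\varphi\in C_c^\infty(\{|\xi|<r_0\})$ whose translates by $2\pi\Z^3$ sum to one. Let $\beta_\nu(\theta)$ be a fixed smooth function of $\theta\cdot\nu$ that is positive for $\theta\cdot\nu>c_0$ and zero otherwise.

The formula for the convolution of two measures on a sphere gives $w_{0,\beta_\nu}(x)^2=\int_{|\xi|<2k}g_\nu(\xi)e^{i\xi\cdot x}d\xi$, where
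\[
g_\nu(\xi)=\frac1{k^2|\xi|}\int_{e\perp\xi,\ |e|=1}\beta_\nu(\theta_+)\beta_\nu(\theta_-)\,de,\qquad
k\theta_\pm=\frac\xi2\pm\Big(k^2-\frac{|\xi|^2}4\Big)^{1/2}e .
\]
On the ball $|\xi-k\nu|\le r_0$ we have $0<|\xi|<2k$, so $g_\nu$ is smooth there. It is also positive there, because choosing $e$ orthogonal to both $\xi$ and $\nu$ gives $\theta_\pm\cdot\nu\ge2c_0$. By (A1) we may define
\[
\hat m_\nu(\xi)=\frac{\varphi(\xi-k\nu)}{(2\pi)^3g_\nu(\xi)\hat v(\xi)} .
\]
The bounds are uniform in $\nu$, since the $g_\nu$ are rotations of one function. The integral in the lemma equals
\[
\int g_\nu\hat m_\nu\hat v\,e^{i\xi\cdot(j-y)}d\xi=\frac1{(2\pi)^3}\int\varphi(\xi-k\nu)e^{i\xi\cdot(j-y)}d\xi=1_{\{j=y\}} .
\]

\subsection{Proof of Proposition \ref{pmed}}

Condition on $\omega'$. This fixes the signals $f_x$ and the phases in $A_y$. Under this conditioning, $\omega$ has independent coordinates, and $\omega''$ has the same law as $\omega$. Put
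\[
\Psi(\omega)=\Phi(\omega)-\omega_y,\qquad\psi_x=Gf_x,\qquad w_x=w_{y,\beta_\nu^x}.
\]
Resample $\omega_j$, and let $d_j$ be its change. By \eqref{tmat} and the symmetry of $G$, the number $(f_x,Gf_x)$ changes by $(\psi_x,t_j\psi_x)$. Lemma \ref{deconv} therefore gives, on $\cG$,
\[
\Psi^j-\Psi=d_j\int m_\nu(x)\,(v_j,\psi_x^2-w_x^2)\,dx+\cO\Big(\sigma\int|m_\nu(x)|\,\|1_j\psi_x\|_2^2\,dx\Big).
\]
The cells are disjoint, so by Minkowski's and H\"older's inequalities,
\[
\Big(\sum_j|\Psi^j-\Psi|^2\Big)^{1/2}\lesssim\int|m_\nu(x)|\Big(\|\psi_x-w_x\|_4\|\psi_x+w_x\|_4+\sigma\|\psi_x\|_4^2\Big)dx .
\]
We have $\|\beta_\nu^x\|_{C^3}\le C(1+|x|)^3$, and $m_\nu$ decays rapidly. By \eqref{focus}, the right side is $\prec\delta$.

Apply \eqref{ES} conditionally on $\omega'$, and then average over $\omega'$. This gives $|\Psi(\omega)-\E[\Psi(\omega)\mid\omega']|\prec\delta$. The same bound holds for $\Psi(\omega'')$, with the same conditional mean. Subtracting, we find
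\[
\big|\omega_y''+\Phi(\omega)-\Phi(\omega'')-\omega_y\big|\prec\delta .
\]

It remains to compare $\Phi^{\rm obs}$ with $\Phi(\omega)$. The truncation at time $T$ is negligible. Given $\omega'$, the contribution of the noise is Gaussian, with standard deviation at most
\[
C\sigma^{-1}\sigma_n\eta^{-1/2}\int|m_\nu(x)|\,\|f_x\|_2^2\,dx\prec\sigma_n\delta^{-2}\le\delta .
\]
Here we used \eqref{focus} and $\sigma_n\le\delta^3$. In view of \eqref{estimator}, the proof is complete.

\subsection{Proof of Proposition \ref{psrc}}

Up to a negligible multiple of $\|p_0\|_2$, \eqref{laplace} and the symmetry of $G$ show that the noiseless part of \eqref{I} is $(\mathcal P_x,p_0)$. We also have $p_0^{\cI}(x)=(\mathcal P_x^0,p_0)$. The two point spread functions are
\[
\mathcal P_x=\frac{1+\sigma V}{(2\pi)^3}\int_{\cI}kz\,Gf_{x,k}\,dk,\qquad
\mathcal P_x^0(x')=\frac1{(2\pi)^3}\int_{\cI}k^2\int_{S^2}e^{ik\theta\cdot(x'-x)}d\theta\,dk .
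\]
By \eqref{focus} and Minkowski's inequality, $\|\mathcal P_x-\mathcal P_x^0\|_4\prec\delta$. The noise term in \eqref{I} does not depend on $p_0$. Given $\omega'$, it is Gaussian with standard deviation at most
\[
C\sigma_n\eta^{-1/2}\int_{\cI}\|f_{x,k}\|_2\,dk\prec\sigma_n\delta^{-1}\le\delta .
\]

The probing signals are linear in $\beta$, and the derivatives of $e^{-ik\theta\cdot(x-y)}$ in $x\in Q_y$ are bounded in $C^3(S^2)$. Both estimates therefore hold for the derivatives in $x$ as well. Any smooth Banach space valued function $Y$ on $Q_y$ satisfies
\[
\sup_{Q_y}\|Y\|\le C\sum_{|\alpha|\le3}\int_{Q_y}\|\partial^\alpha Y\|\,dx .
\]
So both estimates hold for the supremum over $Q_y$. The proposition follows from $|(\mathcal P_x-\mathcal P_x^0,p_0)|\le\|\mathcal P_x-\mathcal P_x^0\|_4\|p_0\|_{4/3}$.

\section{Conclusion}\label{s:conc}

For weak random composites with separated phases, the noisy response of an array determines the realization up to an optical depth that is a power of the mean free path in wavelengths. Sources at that depth can then be imaged stably and at the diffraction limit. The exponential loss with depth and the exchange of resolution for stability found in \cite{BPR} can thus both be overcome when active data are available.

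Two questions remain open. The first is to treat amplitudes whose law has no gaps. Rounding would then have to be replaced by a contraction argument for the errors. The second is to find the largest depth at which reconstruction is possible. Our value of $\kappa_0$ is limited by the powers of $\tau$ lost in Lemma \ref{apriori} and Proposition \ref{illum}, and we do not expect it to be sharp.

\end{document}
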